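\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}

\title{A near-linear time approximation scheme for transshipment\\ with an arbitrarily small power of $1/\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a faster approximation scheme for transshipment, the uncapacitated minimum cost flow problem in undirected graphs. The input is a connected graph with $n$ vertices and $m$ edges, arbitrary positive real edge costs, real demands that sum to zero, and an accuracy $\eps>0$. For every fixed $\gamma>0$, our randomized algorithm runs in $O(\eps^{-\gamma}m\log^{O(\gamma^{-3})}n)$ time. With high probability, it returns a flow that meets the demands exactly and costs at most $1+\eps$ times the optimum. Earlier schemes with polylogarithmic overhead in $n$ depend at least linearly on $1/\eps$, even for polynomially bounded costs. We also obtain a deterministic $O(\eps^{-1}m\log^{O(1)}n)$ bound for real costs, improving the $\eps^{-2}$ dependence of Fox.

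We reduce the problem to graphs made of low-diameter pieces that are joined by very few edges. A static cost approximator moves flow between the pieces. Inside them, we use a dynamic expander hierarchy whose depth is a constant depending only on $\gamma$.
\end{abstract}

\section{Introduction}

Consider a connected undirected graph $G=(V,E)$ with $n$ vertices, $m$ edges, and \emph{costs} $c\in\R_{>0}^E$, together with \emph{demands} $b\in\R^V$ that sum to zero. Orient the edges arbitrarily and let $I$ be the vertex-edge incidence matrix, so that $(If)(v)$ is the net amount leaving $v$ under a \emph{flow} $f\in\R^E$. The flow \emph{routes} $b$ if $If=b$, and it is a \emph{circulation} if $If=0$. Its cost is $c(f)=\sum_e c(e)|f(e)|$. The \emph{transshipment} problem asks for a flow that routes $b$ at the least possible cost $\OPT(b)$. Its special cases include shortest paths and optimal transport in graph metrics.

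\subsection{Recent results}

Orlin~\cite{Orl93} solves the problem exactly for real inputs in $O(n\log n\,(m+n\log n))$ time. For polynomially bounded integer inputs, exact solutions take $(m+n^{3/2})\log^{O(1)}n$ time~\cite{BLN20} or $m^{1+o(1)}$ time~\cite{CKL22,BCK23}. The best form of the latter bound that we know of is $m\cdot e^{O(\log^{3/4}m\,\log\log m)}$, due to van den Brand et al.~\cite{BCK24}.

Approximation schemes avoid this superpolylogarithmic overhead. Building on Sherman's preconditioning framework~\cite{She17}, Li~\cite{Li20} and Andoni, Stein, and Zhong~\cite{ASZ20} found $(1+\eps)$-approximate flows in $O(\eps^{-2}m\log^{O(1)}n)$ time for polynomially bounded costs. Rozho\v{n} et al.~\cite{RGH22} achieved this deterministically, and Fox~\cite{Fox24} did so deterministically for arbitrary positive real costs. Accelerated methods for box-simplex games~\cite{AJJ22,JT23} reduce $\eps^{-2}$ to $\eps^{-1}$. In particular, Grunau, Kyng, and Zuzic~\cite{GKZ25} give a deterministic $O(\eps^{-1}m\log^{O(1)}n)$ time scheme for polynomially bounded costs. To our knowledge, no scheme with polylogarithmic overhead in $n$ had a sublinear dependence on $1/\eps$.

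\subsection{Our results}

We show that the exponent of $1/\eps$ can be made arbitrarily small. For every fixed $\gamma>0$, we compute a $(1+\eps)$-approximate flow with high probability in
\[O\bigl(\eps^{-\gamma}\,m\log^{O(\gamma^{-3})}n\bigr)\]
time, for arbitrary positive real costs and real demands. The parameter $\gamma$ may also shrink with $\eps$. For example, at $\eps=2^{-\sqrt{\log n}}$ we take $m\cdot2^{O(\log^{2/5}n)}$ time, whereas the best of the bounds above for sparse graphs is $m\cdot 2^{\Theta(\sqrt{\log n})}$. Our first reduction is deterministic, and it also extends the deterministic $\eps^{-1}$ bound of~\cite{GKZ25} to real costs.

\subsubsection*{Pieces and connectors}

\paragraph*{Prior work}
Near-linear time schemes take gradient steps using one static cost approximator~\cite{She17,Zuz23}. They make at least $1/\eps$ passes over the graph. Almost-linear time algorithms instead update an edge only when its flow changes noticeably, and they use a dynamic data structure to find the next step~\cite{CKL22,BCK24}. That structure is recursive. Each level loses a factor, and the number of levels grows with $n$.

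\paragraph*{Using each method where it is cheap}
We arrange for the static approximator to see only a small fraction of the edges. Fix a current flow, and decompose its difference from an optimal flow into cycles. A sparse random set of vertices cuts these cycles into segments with few edges, as in the sampling argument of Ullman and Yannakakis~\cite{UY91}. For each length scale, we make copies of low-diameter clusters of $G$, called \emph{pieces}. We join the pieces by \emph{connectors} at the sampled vertices only. Optimizing in this graph closes an inverse polylogarithmic fraction of the optimality gap, so we can repeat in the manner of iterative refinement~\cite{AKPS19}.

Connectors are so scarce that we can afford to track their flows very precisely and to make $(\eps^{-1}\log n)^{O(1)}$ passes over them. Within a piece, the diameter is at most $(\eps^{-1}\log n)^{O(1)}$ times the cheapest edge. Excess that cannot be routed accurately there can therefore be tolerated, provided it is a $(\eps/\log n)^{O(1)}$ fraction of the total flow.

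\subsubsection*{Cut trees and comparison to \cite{BCK24}}

Inside the pieces we follow the dual method of van den Brand et al.~\cite{BCK24}, which shifts vertex potentials along cuts found in a dynamic tree cut sparsifier. We also follow their plan for building the tree: a boundary-linked expander hierarchy~\cite{GRST21} under deletions, followed by batching to handle insertions. Their sparsifier has a purely multiplicative guarantee and loses $m^{o(1)}$. Ours is allowed an additive error, which lets every recursion stop at constant depth. We give full proofs, because we need this different trade-off at each stage.

\subsubsection*{What remains open}

The ideal result would be a deterministic $m\log^{O(1)}(n/\eps)$ time algorithm, and we do not achieve it. Even a randomized one would detect perfect matchings in bipartite graphs in near-linear time: use unit costs, demands $1$ and $-1$ on the two sides, and $\eps=1/n$. Such a bound appears to be open; see~\cite{KMPS26} for the state of exact flow algorithms. Our sublinear dependence on $1/\eps$ also uses randomness in several places, including expander decomposition, for which we know of no deterministic near-linear time algorithm.

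\subsection{Organization}

Section~\ref{sec:tools} fixes conventions and lists the results we use. Section~\ref{sec:pieces} reduces the problem to piece graphs. Section~\ref{sec:tree} builds the dynamic cut tree and can be read independently of Section~\ref{sec:pieces}. Section~\ref{sec:descent} solves the problem on piece graphs, and Section~\ref{sec:scheme} states and proves the main theorems.

\section{Conventions and known tools}\label{sec:tools}

We work on a real RAM with access to random numbers. The input graph may be assumed simple. The graphs we build may be disconnected and may have loops and parallel edges. A graph has \emph{size} $N$ if it has at most $N$ vertices and at most $N$ edges. We write $\partial A$ for the set of edges with exactly one endpoint in $A$. A function applied to a set denotes the sum of its values.

Fix $\eps\in(0,1)$ and an integer $t\ge1$. Let $L$ be a large constant integer multiple of $\lceil\lg(m/\eps)\rceil+t^5$, so that $L$ exceeds any absolute constant we need. Put $\zeta=\eps/L^4$. The letter $C$ denotes sufficiently large absolute constants. Call a quantity \emph{mild} if it is at most
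\[\eps^{-O(1/t)}\,(2^tL)^{O(t^3)}.\]
Our goal is a running time of $m$ times a mild factor. Mild quantities and the sizes of all our graphs are $2^{O(L)}$. \emph{With high probability} means with probability at least $1-2^{-CL}$, which suffices for a union bound over the whole execution.

We use five known results, each on graphs of size $N$ and, where appropriate, one component at a time.

\begin{description}
\item[Cost approximation~\cite{Fox24}.] A $2$-approximate transshipment can be found deterministically in $NL^{O(1)}$ time. In the same time one can build a matrix $P$, and multiply by $P$ or $P^T$, such that $\OPT(b)\le\|Pb\|_1\le\alpha\OPT(b)$ for all demands $b$. Here $\alpha=O(L^3)$.

\item[Clustering~\cite{MPX13,MPVX15}.] Given $x>0$, in $NL^{O(1)}$ time one can randomly partition the vertices into clusters. With high probability, each cluster induces a subgraph of diameter $O(Lx)$. Any fixed walk of length at most $2x$ stays in one cluster with probability at least $1/2$.

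\item[Maximum flow~\cite{Pen16}.] A $(1-1/p)$-approximate maximum flow in an undirected graph can be found with high probability in $Np^3L^{O(1)}$ time. Real capacities are first reduced to a polynomial range as in~\cite{CKM11}.

\item[Connectivity~\cite{HLT01}.] Connected components can be maintained under edge deletions in $O(L^2)$ amortized time. When a component splits, its smaller side can be listed in $O(L)$ time per vertex.

\item[Expander decomposition~\cite{SW19}.] Let $1/\phi$ be a large integer, and give the vertices of a multigraph \emph{weights} $w(v)\ge\phi\deg(v)$ that are multiples of $\phi$. Call $w$ \emph{expanding} if $|\partial S|\ge\min\{w(S),w(X\setminus S)\}$ for every component $X$ and every $S\subseteq X$. A \emph{sparse cut} deletes $\partial S$ for such a pair with $|\partial S|\le CL^2\min\{w(S),w(X\setminus S)\}$. With high probability, in $w(V)\phi^{-2}L^{O(1)}$ time, one can perform a sequence of sparse cuts after which $w$ is expanding.
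\end{description}

The last statement is the algorithm in~\cite[Section~2]{SW19}, which repeatedly splits along cuts of conductance $O(\phi L^2)$. We run it with parameter $6\phi$, add loops to make the degrees $w(v)/\phi$, and separate components before each recursive call.

\section{Layers and pieces}\label{sec:pieces}

To \emph{improve} a flow $f$ \emph{with error} $\zeta'$ is to find a flow with the same demands whose cost is at most $\min\{c(f),\ \OPT+\zeta'c(f)\}$. Both reductions in this section copy the edges, divide $f$ among the copies, and improve the divided flow.

\subsection{Copying edges}

Let $Z=c(f)$, and let $f^*$ be an optimal flow with the same demands. Decompose $f^*-f$ into at most $|E|$ simple cycles, each carrying a positive \emph{amount} in the direction of $f^*-f$ on all its edges. The sum of amount times length over these cycles is $c(f^*-f)\le2Z$. We use them only in the analysis.

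A \emph{$K$-fold copy} of $G$ is a graph $G'$ whose edges are \emph{connectors} and \emph{copies} of edges of $G$, with at most $K$ copies of each edge. It has costs $c'$ and a flow $f'$, which is zero on connectors. Each copy $e'$ of an edge $e$ has a \emph{floor} $\ell(e')$. If $c(e)\ge\ell(e')$, the copy is \emph{exact}, with $c'(e')=c(e)$ and $f'(e')=f(e)/K$. Otherwise $c'(e')=\ell(e')$ and $f'(e')=0$. For a flow $\Delta'$ in $G'$, let $\pi\Delta'$ be the flow in $G$ obtained by summing over copies.

\begin{lemma}\label{lem:copy}
We have $c'(f')\le Z$, and the following hold.
\begin{enumerate}
\item[(a)] Every flow $\Delta'$ in $G'$ satisfies $c(f+\pi\Delta')-Z\le c'(f'+\Delta')-c'(f')$.
\item[(b)] Suppose each traversal of an edge $e$ by a cycle of amount $a$ is either omitted or assigned to a copy $e'$, to which it contributes flow $a/K$. Let $\Delta'$ be the resulting flow plus connector flows of total cost $Y$. Then
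\[c'(f'+\Delta')-c'(f')\le(\OPT-Z+\mathcal E)/K+Y,\]
where $\mathcal E$ sums $2a\ell(e')$ over assigned traversals and $a\,c(e)$ over omitted ones.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bound is immediate. Part (a) is the triangle inequality on each edge $e$, after writing $f(e)$ as the flows on its exact copies plus a remainder of the same sign.

For (b), fix $e$ and put $\Delta=f^*(e)-f(e)$ and $D=c(e)(|f^*(e)|-|f(e)|)$. Then $D\ge-c(e)|\Delta|$. Consider a copy that is assigned a fraction $\nu$ of $\Delta$. If it is exact, its cost changes by at most $\nu D/K$ by convexity. Otherwise its cost changes by $\nu\ell(e')|\Delta|/K\le\nu(D+2\ell(e')|\Delta|)/K$. An omitted fraction $\nu$ satisfies $0\le\nu(D+c(e)|\Delta|)/K$. The fractions for each edge sum to $1$, and the values $D$ sum to $\OPT-Z$.
\end{proof}

Suppose (b) yields a circulation with $\mathcal E+KY=O(\zeta Z)$. If we improve $f'$ with error $\zeta'\ge\zeta$ and project back, the new cost $Z_{\mathrm{new}}$ satisfies
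\begin{equation}\label{eq:refine}
Z_{\mathrm{new}}-\OPT\le(1-1/K)(Z-\OPT)+O(\zeta'Z).
\end{equation}
We always keep the cheaper of the old and new flows. Since $e^{-L}\le\zeta$, repeating $KL$ times improves $f$ with error $O(K\zeta')$.

\subsection{Bounding the costs}

The first reduction uses minors like the layer graphs of~\cite{Fox24}.

\begin{lemma}\label{lem:layers}
Let $\zeta'\ge\zeta$. Improving a flow in the input graph with error $O(L\zeta')$ reduces deterministically, in $mL^{O(1)}$ time, to $O(L^2)$ improvements with error $\zeta'$ in graphs of size $O(mL)$ with costs in $[1,n/\zeta]$.
\end{lemma}
\begin{proof}
Let $x_1$ be the largest cost, and let $x_{j+1}$ be the largest cost that is at most $x_j/2$. Put $\ell_j=\zeta x_j/n$. Form layer $j$ by deleting edges of cost above $x_j$, contracting edges of cost at most $\zeta\ell_j/n$, and discarding isolated vertices. Give its edges floor $\ell_j$. Each edge survives in at most $K=O(L)$ layers, and all layers can be built by sorting and union-find. Let $G'$ be their disjoint union. Dividing the costs in layer $j$ by $\ell_j$ and multiplying its flows by $\ell_j$ puts the costs in $[1,n/\zeta]$ without changing the problem.

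Assign each cycle to the layer $j$ for which its costliest edge has cost in $(x_j/2,x_j]$, omitting contracted edges. This gives a circulation. A cycle of amount $a$ contributes at most $2an\ell_j=2\zeta ax_j$ to $\mathcal E$, so $\mathcal E\le8\zeta Z$.

Now let $\Delta'$ be the circulation found by improving $f'$. It satisfies $c'(\Delta')\le2Z$. Its part $\Delta'_j$ in layer $j$ projects to a flow that is balanced on each contracted set, though perhaps not at each vertex. Each contracted set is spanned by edges of a minimum spanning tree of $G$ with total cost at most $\zeta\ell_j$. Routing the imbalance along this tree costs at most $\zeta\ell_j\|\Delta'_j\|_1\le\zeta c'(\Delta'_j)$. Tree routing is linear, so one pass handles all layers, at cost at most $2\zeta Z$. Hence \eqref{eq:refine} holds.
\end{proof}

\subsection{Piece graphs}

A \emph{piece graph} with parameter $\eta\le\zeta$ consists of vertex-disjoint \emph{pieces}, additional vertices called \emph{hubs}, and connectors. Each piece $Q$ has a \emph{scale} $x_Q$, edge costs in $[\eta x_Q,2x_Q]$, and diameter $O(Lx_Q)$. Each connector joins a vertex of a piece $Q$ to a hub and has cost $\zeta x_Q$. The flow to be improved is always zero on the connectors.

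\begin{lemma}\label{lem:pieces}
Let $1\le B\le(L/\eps)^{O(1)}$. Consider a graph of size $N_0$ with costs in $[1,2^{O(L)}]$. With high probability, improving a flow in it with error $O(L^2\zeta)$ reduces, in $N_0L^{O(1)}$ time, to $O(L^3)$ improvements with error $O(\zeta)$ in piece graphs. These have size $N=O(N_0L^2)$, at most $N/B$ connectors, and $1/\eta=O(BL/\zeta)$.
\end{lemma}
\begin{proof}
Put $h=\lceil CBL\rceil$ and $\eta=\zeta/h$. We use fresh randomness in each repetition of \eqref{eq:refine}, so the cycles are fixed before we sample.

If $h>N_0$, choose no portals. Otherwise make each vertex a \emph{portal} with probability $1/(2B)$. With high probability there are at most $N_0/B$ portals, and every $h$ consecutive vertices of a cycle include one. A cycle with at most $h$ edges is a single \emph{segment}. Cut every other cycle into segments at its portals. Each segment then has at most $h$ edges.

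Let $x$ range over the $O(L)$ powers of two needed to cover the lengths of simple paths and cycles. For each $x$, delete edges of cost above $2x$, raise the remaining costs to the floor $\eta x$, and compute $CL$ independent clusterings. Each cluster's induced subgraph becomes a separate piece of scale $x$. Create one hub for each portal and connect it to every copy of that portal. This is a $K$-fold copy with $K=O(L^2)$, and it has the stated size. Connectors only link copies of the same vertex, so circulations project to circulations.

A segment with length in $(x/2,x]$ has length at most $x+h\eta x\le2x$ after costs are raised. With high probability, every segment therefore lies in some piece of its scale $x$. Assign it to that piece, and link consecutive segments through their hub. This gives a circulation. A segment of amount $a$ contributes at most $2ah\eta x=2\zeta ax$ to $\mathcal E$ and at most $2\zeta ax/K$ to $Y$. Thus $\mathcal E+KY\le16\zeta Z$, and \eqref{eq:refine} applies.
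\end{proof}

\section{A dynamic cut tree}\label{sec:tree}

Fix a parameter $\Lambda$ with $2\le\Lambda\le(L/\eps)^{O(1)}$, and set
\[p=\lceil\Lambda^{1/t}\rceil,\qquad r=t^2,\qquad k=\lceil\Lambda^{1/r}\rceil,\qquad 1/\phi=CkL^4.\]
Both $p$ and $\phi^{-t}$ are mild.

Consider a graph with positive capacities $u$ of total at most $U$. We approximate it by a rooted tree whose nodes include its vertices. Every non-root node $y$ has a capacity $\cp(y)>0$, and $V_y$ denotes the set of vertices in the subtree of $y$. We call this a \emph{$\kappa$-cut tree} if it has two properties.
\begin{enumerate}
\item[(T1)] Given $y$, we can sample an edge (or nothing) in mild time so that each $e\in\partial V_y$ is returned with probability at least $u(e)/\cp(y)$. In particular, $u(\partial V_y)\le\cp(y)$.
\item[(T2)] Every $A\subseteq V$ extends to a node set $A'$ with $A'\cap V=A$ such that the nodes separated from their parents by $A'$ have total capacity at most $\kappa\,(u(\partial A)+U/\Lambda)$.
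\end{enumerate}
We maintain such a tree in four stages. Apart from sampling in (T1), only the static expander decomposition is randomized. It succeeds with high probability on any input, so updates may be chosen adaptively.

\subsection{Trimming}

The first lemma is a weighted form of the expander pruning of~\cite{SW19,GRST21}. Start with a multigraph $\Gamma^0$ and expanding weights $w^0\ge\phi\deg$. Edges are deleted over time, and vertices receive \emph{loads}. Weights and loads are multiples of $\phi$. We maintain a growing set $\Pi$ of \emph{pruned} vertices. For each component $X$ of $\Gamma^0$, we call $X\setminus\Pi$ a \emph{core}. An edge is \emph{lost} once it is deleted or has a pruned endpoint. For $v\notin\Pi$, let $\ell(v)$ be its total load plus its number of lost edges.

\begin{lemma}\label{lem:trim}
Let $J$ be the number of deletions plus the total load so far. We can maintain $\Pi$ in total time $O(JL/\phi^2)$ so that $w^0(\Pi)\le16J$ and the following holds. If a core is divided into two sides with $z$ surviving edges between them, then one side $S$ satisfies $w^0(S)+\ell(S)\le7z$. In particular, cores are connected.
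\end{lemma}
\begin{proof}
We run push-relabel on tokens of size $\phi$. Each edge that is not lost can carry $2$ units of flow in either direction, and $v$ can absorb $w^0(v)$ units. We keep the invariant that the tokens at each unpruned $v$ amount to at least
\[\text{load}(v)+2\cdot\text{lost}(v)+\text{net inflow to $v$ on edges that are not lost}.\]
A load adds its own amount of tokens, and a deletion adds $4$ units at both endpoints. Both preserve the invariant.

Labels start at zero, and we process unabsorbed tokens one at a time. A token at $v$ is absorbed if there is room. Otherwise it is pushed along a residual edge to a vertex whose label is one smaller. If no such edge exists, the label of $v$ increases. As usual, no residual edge descends by two or more labels, and vertices with positive labels are full.

Suppose a label reaches $h=CL/\phi$. Let $S_j$ be the set of unpruned vertices with label at least $j$. Let $z_j$ count the edges, not yet lost, between labels $j$ and $j-1$. Measure volume by degrees in $\Gamma^0$. Since $\vol(S_{j-1})\ge\vol(S_j)+z_j$, some $j\ge1$ has $z_j\le\phi\vol(S_j)/8$. Scanning down from $h$ finds the largest such $j$ in $O(h+\vol(S_j))$ time. We prune $S_j$ and stop processing its tokens. Each of the $z_j$ edges adds $4$ units at its lower endpoint. Every other newly lost edge leaving $S_j$ was carrying $2$ units into its lower endpoint, so the invariant persists.

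This step creates at most $w^0(S_j)/2$ units. The total ever created is thus at most $8J+w^0(\Pi)/2$. It is also at least $w^0(\Pi)$, because pruned vertices are full. So both quantities are at most $16J$. Full vertices hold at least as many tokens as their degrees, so relabeling and edge scans take $O(h)$ time per token. The number of pushes is at most $h$ per token plus the number of relabels. This proves the time bound.

Finally, when all tokens are absorbed, summing the invariant over a side $S$ gives
\[\text{load}(S)+2\cdot\text{lost}(S)\le w^0(S)+2z.\]
One side has $w^0(S)\le w^0(X)/2$, and for that side expansion gives $w^0(S)\le z+\text{lost}(S)$. Hence $\ell(S)\le3z$ and $w^0(S)\le4z$.
\end{proof}

\subsection{Maintaining expansion by sparse cuts}

Trimming may remove a set that is not separated by a sparse cut. We need to delete only sparse cuts, as in the decomposition of Hua et al.~\cite{HKPW23}. We achieve this with nested batches in the style of~\cite{NSW17}.

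Let $\Gamma$ be a multigraph with positive weights $w\ge\phi\deg$ that are multiples of $\phi$. It undergoes batches of edge insertions, edge deletions, vertex insertions, and weight increases. No batch may connect two vertices that were disconnected before it. An edge update has \emph{mass} $1$, and any other update has mass equal to the weight it adds. Let $M$ bound the total mass, counting the initial graph.

\begin{lemma}\label{lem:sparse}
With high probability, in total time $M$ times a mild factor, we can perform sparse cuts after each batch so that the following holds. For every vertex set $A$, some union $\bar A$ of components satisfies
\[w(A\triangle\bar A)\le8^t|\partial A|+O(M/\Lambda).\]
If the final total weight is $W$, the cuts delete $O(L^3W)$ edges in all.
\end{lemma}
\begin{proof}
We maintain graphs $\Gamma=\Gamma_0,\Gamma_1,\dots,\Gamma_t$. Each level $j<t$ runs Lemma~\ref{lem:trim} on a snapshot of $\Gamma_j$ with expanding weights. A deleted snapshot edge is passed on as a deletion. An inserted edge loads each endpoint by $1$, and a weight increase loads its vertex by the same amount. Pruned vertices and vertices added since the snapshot are called \emph{loose}. We obtain $\Gamma_{j+1}$ from $\Gamma_j$ by contracting each core, summing weights, and dropping loops. Untouched isolated vertices are represented implicitly.

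Contracted sets are connected, so all the $\Gamma_j$ have the same components. Distinct cores of a level were disconnected at its snapshot and remain so. Hence each component of $\Gamma_{j+1}$ contains at most one contracted core of level $j$.

When a vertex is pruned, we add it to $\Gamma_{j+1}$ and delete and reinsert its edges. Its former core loses weight. We do not report this decrease to the trimming at level $j+1$, where snapshot weight plus load remains an upper bound on true weight. Let $J_j$ be the mass that $\Gamma_j$ has received since its snapshot. By Lemma~\ref{lem:trim}, its loose vertices weigh $O(J_j)$, and it has passed mass $O(J_j/\phi)$ to $\Gamma_{j+1}$.

\emph{Rebuilding.} Initially we rebuild level $0$. After each batch we rebuild the lowest level $j<t$ with $J_j>M/p^{j+1}$, if there is one. To do so, we run the static expander decomposition on $\Gamma_j$ and delete the cut edges from $\Gamma$. These are sparse cuts of $\Gamma$. They lie in no core of a lower level, so those levels need no further trimming. We then take new snapshots at level $j$ and at all higher levels, whose graphs now have no edges.

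For $j\ge1$, a contracted core may be too heavy for the static algorithm's time bound. While running it, we cap that core's weight at the total weight of the other vertices in its component. The capped weight is still at least $\phi$ times the degree. Cuts that are sparse for capped weights are sparse for true weights. Expansion also transfers to true weights, since the side avoiding a capped core is always a lighter side.

As $J_{j-1}\le M/p^j$, the non-isolated vertices have total capped weight $O(M/p^j)$. The rebuild therefore costs $p\phi^{-2}L^{O(1)}$ per unit of $J_j$. The same holds for $j=0$. Level $j$ receives total mass at most $M(C/\phi)^j$, which proves the time bound.

\emph{Expansion.} Put $A_0=A$. Given $A_j\subseteq V(\Gamma_j)$, in each core move the side $S$ provided by Lemma~\ref{lem:trim} across the cut. Call the result $A_{j+1}$; it is a vertex set of $\Gamma_{j+1}$. The moved weight is at most $7|\partial A_j|$. Every newly cut edge is a lost or inserted edge at a moved vertex, and is counted by $\ell$. So $|\partial A_{j+1}|\le8|\partial A_j|$. The total moved weight is at most $8^t|\partial A|$. In $\Gamma_t$, put each component on the side of its core, if it has one. This moves only loose weight, of which there is $O(J_{t-1})=O(M/\Lambda)$.

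\emph{Number of cut edges.} Consider $\sum_Xw(X)\lg(w(X)/\phi)$ over the components $X$. It is nonnegative, and adding weight $a$ raises it by $O(aL)$. Components never merge, and splitting one lowers the sum by at least the weight of the lighter side. The lighter sides of all sparse cuts thus weigh $O(LW)$ in total.
\end{proof}

\subsection{A cut tree under deletions}

Let $G$ have size $N$ and total capacity at most $U$, and suppose its edges are being deleted. Set $\theta_i=U/(Nk^{i+1})$ for $0\le i\le r$. Each edge has a \emph{level} that only increases. Initially it is the least $i<r$ with $u(e)\ge\theta_i$, or $r$ if there is none.

Let $\mathcal P_i$ be the partition into components of the edges of level below $i$. Thus $\mathcal P_0$ consists of the single vertices, and each partition only gets finer over time. The tree has a node for each part of $\mathcal P_0,\dots,\mathcal P_r$, with parents given by containment, and a root above $\mathcal P_r$. When a part splits, the side with more vertices keeps the node. Each vertex therefore changes nodes $O(L)$ times per level.

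An edge $e$ \emph{arrives} at a node $S\in\mathcal P_i$ when, for the first time, it has level at least $i$ and a given endpoint of it lies in $S$. Each edge has $O(L)$ arrivals per level. Let $\nu(S)$ be $1$ plus the sum of $\lceil u(e)/\theta_i\rceil$ over all arrivals at $S$ so far. Let $\cp(S)$ be $\theta_i$ times $\nu(S)$ rounded up to a power of two.

For $i<r$, let $\Gamma_i$ be the multigraph on $\mathcal P_i$ with $\lceil u(e)/\theta_i\rceil$ parallel edges for each edge $e$ of level $i$, omitting loops. Its components are the parts of $\mathcal P_{i+1}$. The weight $w(S)$ is $\phi\nu(S)$ plus an extra term. The extra term grows by $\phi\lceil u(e)/\theta_{i+1}\rceil$ when, for the first time, $e$ has level above $i$ and a given endpoint of it lies in $S$.

We run Lemma~\ref{lem:sparse} on each $\Gamma_i$, processing levels in increasing order. A split of a part is passed on as a new vertex together with edge deletions and insertions. An edge whose copies are cut is promoted to level $i+1$. The resulting weight increases form another batch, and we repeat until nothing more is cut.

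\begin{lemma}\label{lem:decremental}
With high probability, this maintains a $\kappa_0$-cut tree of depth $r+1$, with $\kappa_0=k(2^tL)^{O(r)}$, in total time $N$ times a mild factor. Its total capacity is $O(rLU)$. Nodes are never removed, and each changes its parent or capacity $O(L)$ times.
\end{lemma}
\begin{proof}
Let $U_i$ be the total capacity of edges that ever have level at least $i$. We show by induction that $U_i\le2U/k^i$, which is clear for $i=0$. The final total weight $W_i$ of $\Gamma_i$ satisfies
\[\theta_iW_i=O(L\phi)\,(N\theta_i+U_i+kU_{i+1})=O(L\phi k)\,(U/k^{i+1}+U_{i+1}).\]
Edges promoted from level $i$ have total capacity $O(L^3)\theta_iW_i$. By the choice of $\phi$, this is at most $\frac14(U/k^{i+1}+U_{i+1})$. Edges that start above level $i$ have total capacity at most $N\theta_i=U/k^{i+1}$. Together these give $U_{i+1}\le2U/k^{i+1}$.

It follows that $\Gamma_i$ receives mass $M=O(LNk)$, which gives the time bound. The capacities at level $i$ sum to $O(L)(U_i+N\theta_i)$. This is $O(LU)$ for every $i$ and $O(LU/\Lambda)$ for $i=r$. A node changes parent only when its parent's size at least halves, and it changes capacity only by at least doubling.

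For (T1), every edge of $\partial S$ has level at least $i$. We store the edges of level at least $i$ incident to $S$ in a balanced search tree. Their total capacity is at most $\cp(S)$, so we can sample as required.

For (T2), put $A_0=A$. Let $A_{i+1}$ be the union of components of $\Gamma_i$ that Lemma~\ref{lem:sparse} provides for $A_i$. Take $A'$ to contain the nodes of $\mathcal P_i$ that lie in $A_i$, for every $i$. Write $c_i=u(\partial A_i)$. The cut $A_i$ has at most $2c_i/\theta_i$ edges in $\Gamma_i$, and $\theta_iM=O(LU)$. Hence
\[E_i:=\theta_i\,w(A_i\triangle A_{i+1})=O(8^tL)\,(c_i+U/\Lambda).\]
The nodes of $\mathcal P_i$ separated from their parents have total capacity at most $2E_i/\phi$. An edge of $\partial A_{i+1}\setminus\partial A_i$ has level above $i$ and an endpoint in $A_i\triangle A_{i+1}$. The extra term in the weights therefore gives
\[c_{i+1}\le c_i+E_i/(k\phi)=c_i+O(L^4)E_i.\]
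Iterating over $i<r$ and adding the capacity of level $r$ proves the bound on $\kappa_0$.
\end{proof}

\subsection{Allowing insertions}

\begin{lemma}\label{lem:tree}
Suppose a graph undergoes $q$ edge insertions, edge deletions, and vertex insertions, in $R$ batches. Suppose it has size $N$ and total capacity at most $U$ initially and after each batch. With high probability, we can explicitly maintain a $\kappa$-cut tree of depth $O(t^3)$, with $\kappa$ mild, in total time $N+q+RN/\Lambda$ times a mild factor.
\end{lemma}
\begin{proof}
We use graphs $G=G_0,G_1,\dots,G_t$ with size bounds $N_j$ and capacity bounds $U_j$. Level $j$ runs Lemma~\ref{lem:decremental} on a snapshot of $G_j$, passing it the deletions of snapshot edges. Call its tree $T_j$. A level $j<t$ restarts from a new snapshot when a batch brings its number of updates above $N_j/p$. Level $t$ restarts after every nonempty batch. A restart also restarts all higher levels.

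In $T_j$ we \emph{mark} the root and the endpoints of inserted edges. We also mark the parent of every marked node, and marks persist until the next restart. The vertices of $G_{j+1}$ are the marked nodes and the vertices added to $G_j$ since its snapshot. Its edges are the surviving inserted edges and, for each marked non-root node $y$, an edge of capacity $\cp(y)$ to the parent of $y$.

Each node has $O(L)$ parents over time. So $q'$ updates to $G_j$ mark $L^{O(r)}q'$ nodes and cause at most $\rho q'$ updates to $G_{j+1}$, where $\rho=L^{O(r)}$. We may take $N_{j+1}=\lceil\rho N_j/p\rceil+1$ and $U_{j+1}=O(rL)U_j\le2\kappa_0U_j$. Since $\rho^t$ is mild, every level receives $q$ times a mild number of updates. Each update pays a mild amount toward the next restart. Finally, $N_t$ is $N/\Lambda+1$ times a mild factor. This proves the time bound.

The tree for $G_t$ is $T_t$. The tree for $G_j$ is the tree for $G_{j+1}$ with the unmarked subtrees of $T_j$ attached to their marked parents. Its depth is at most $(t+1)(r+1)$.

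For (T1), an unmarked node of $T_j$ has no endpoint of an inserted edge below it, so its own sampler works. For any other node $y$, first sample an edge of $G_{j+1}$. Return it if it is an inserted edge. If it joins a marked node $S$ to its parent, sample from $S$ in $T_j$. For any snapshot edge $e\in\partial V_y$, the path in $T_j$ between its endpoints contains a marked tree edge that crosses the cut of $y$ in $G_{j+1}$. Let $S$ be its lower node. Then $e\in\partial S$, and $e$ is returned with probability at least $(\cp(S)/\cp(y))\cdot(u(e)/\cp(S))$.

For (T2), first extend $A$ in $T_j$. This defines a cut of $G_{j+1}$ of capacity at most $\kappa_0(u(\partial A)+U_j/\Lambda)$. Extend that cut in the tree for $G_{j+1}$, which has some quality $\kappa'$. The combined tree has quality at most $\kappa_0(1+3\kappa')\le4\kappa_0\kappa'$. Hence $\kappa\le(4\kappa_0)^{t+1}$, which is mild.
\end{proof}

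\section{Descent on a piece graph}\label{sec:descent}

Let $G$ be a piece graph of size $N$ with at most $N/B$ connectors. We are given a flow of cost $Z>0$ that is zero on the connectors. Its demands $b$ vanish on the hubs and sum to zero on each piece. We will find a flow that routes $b$ at cost $\OPT+O(\zeta Z)$.

Choose $H=O(L/\zeta)$ so that every piece $Q$ has diameter at most $(H-1)\zeta x_Q$. Set
\[\delta=\zeta/L,\qquad\omega_0=(HL/\delta)^2,\qquad B=H^2L^9/\delta^2.\]
None of these depends on $\eta$, so we may use this $B$ in Lemma~\ref{lem:pieces}. We then put
\[s_0=\delta\eta/\sqrt{\omega_0},\qquad\Lambda=BL^3/s_0=(L/\eps)^{O(1)}.\]

\subsection{The objective}

Replace each edge by two opposite \emph{arcs}. An arc $a$ has weight $\omega_a=\omega_0$ if it comes from a connector, and $\omega_a=1$ otherwise. The total weight $W$ is at most $4N$. We write $x_a$ and $x_v$ for the scale of the piece that an arc $a$ or a non-hub vertex $v$ belongs or attaches to.

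Define a convex function $\beta$ by $\beta(0)=1$ and
\[\beta'(\tau)=\begin{cases}1/(1-\tau)&\tau\le0,\\(1+\tau/L)^L&\tau\ge0.\end{cases}\]
Then $0\le(\ln\beta')'(\tau)\le1/\max\{1,1-\tau\}$. For $\tau\le0$ we have $\beta(\tau)=1-\ln(1-\tau)$. For $\tau\ge0$ we have $\frac12(1+\tau/L)^{L+1}\le\beta(\tau)\le(1+\tau/L)^{L+1}$.

For potentials $\psi\in\R^V$ and an arc $a=(v,v')$, put $\nabla\psi(a)=\psi(v)-\psi(v')$. Given $\mu>0$, define
\[\tau_a=\frac{\nabla\psi(a)-c(a)}{\delta c(a)},\qquad
f_\psi(a)=\frac{\mu\omega_a\beta'(\tau_a)}{\delta c(a)},\qquad
\Phi(\psi)=\mu\sum_a\omega_a\beta(\tau_a)-\langle b,\psi\rangle+\OPT.\]
The negative gradient of $\Phi$ is the \emph{excess} $b-If_\psi$. The algorithm never evaluates $\Phi$ itself.

We work in \emph{phases}, starting with $W\mu=Z$ and $\psi=0$. We halve $\mu$ between phases and stop after the first phase with $W\mu\le2\zeta Z$. Thus $\delta LZ\le W\mu\le Z$ throughout. We will maintain
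\begin{equation}\label{eq:inv}
\Phi(\psi)\le W\mu L.
\end{equation}
It holds initially, when $\Phi\le W\mu+\OPT\le2W\mu$.

\begin{lemma}\label{lem:objective}
We always have $\Phi(\psi)\ge-O(W\mu L)$. If \eqref{eq:inv} holds, then $\max_a\tau_a=O(L)$ and $c(f_\psi)=O(W\mu L/\delta)$.
\end{lemma}
\begin{proof}
Let $\tau^*=\max\{0,\max_a\tau_a\}$ and $\Sigma=\sum_{\tau_a>0}\omega_a\beta(\tau_a)$. Since $|\nabla\psi(a)|\le(1+\delta\tau^*)c(a)$, weak duality gives $\langle b,\psi\rangle\le(1+\delta\tau^*)\OPT\le\OPT+\tau^*W\mu$. The values of $\tau$ on opposite arcs sum to $-2/\delta$. So $\tau_a\ge-2/\delta-\tau^*$, and $\beta(\tau_a)\ge-O(L)-\tau^*$. Hence
\[\Phi/\mu\ge\Sigma-O(WL)-2W\tau^*.\]
If $\tau^*\ge CL$, then $\Sigma\ge\frac12(1+\tau^*/L)^{L+1}\ge4W\tau^*$, because $W=2^{O(L)}$. In either case $\Phi/\mu\ge\Sigma/2-O(WL)$. Under \eqref{eq:inv} we get $\Sigma=O(WL)$, and so $\tau^*=O(L)$. Also $\delta c(f_\psi)/\mu=\sum_a\omega_a\beta'(\tau_a)\le W+2\Sigma$.
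\end{proof}

Within a phase we alternate between \emph{local rounds} and \emph{global steps}. Both decrease $\Phi$. By Lemma~\ref{lem:objective}, the total decrease in a phase is $O(W\mu L)$.

\subsection{Local rounds}

Let $G^\circ$ be $G$ with all hubs merged into one vertex $o$. For a vertex $v$ of a piece $Q$, we represent its potential as $\psi(v)=\psi_Q+x_Qz(v)$. To \emph{shift} a set $A\not\ni o$ by $\Delta$ is to add $\Delta$ to $z$ on $A$. If $o\in A$, we shift the complement by $-\Delta$ instead. A shift changes $\nabla\psi(a)$ by $\pm x_a\Delta$ on the arcs of $\partial A$ in $G^\circ$, and on no other arcs.

Define the \emph{scaled excess} by $d(v)=x_v(b-If_\psi)(v)$ for $v\ne o$, and choose $d(o)$ so that $d$ sums to zero. Shifting $A$ changes $\Phi$ at rate $-d(A)$.

To \emph{refresh} an arc is to record the current values
\[\tilde f(a)=f_\psi(a),\qquad u(a)=\frac{x_af_\psi(a)}{\sqrt{\omega_a}},\qquad s(a)=\frac{\delta c(a)\max\{1,1-\tau_a\}}{x_a\sqrt{\omega_a}}.\]
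They satisfy $u(a)s(a)\ge\mu$ and $s(a)\ge s_0$. All arcs are refreshed at the start of a phase. Let $\tilde d$ be the scaled excess of $\tilde f$.

The \emph{drift} of an arc is the total absolute shift across it since its last refresh. Suppose the drift is at most $\xi s(a)$, where $\xi\le1/16$. Then $\tau_a$ has moved by at most $\xi/\sqrt{\omega_a}$ times the recorded value of $\max\{1,1-\tau_a\}$. Our bound on $(\ln\beta')'$ shows that $\ln f_\psi(a)$ has moved by at most $\xi/((1-\xi)\sqrt{\omega_a})$. Therefore
\begin{equation}\label{eq:stable}
x_a|f_\psi(a)-\tilde f(a)|\le2\xi u(a).
\end{equation}

We have $x_a\le c(a)/\eta$. So by Lemma~\ref{lem:objective} and \eqref{eq:stable}, both $\sum_au(a)$ and $\|\tilde d\|_1$ are bounded by some $U=O(W\mu L/(\delta\eta))$. For $\|\tilde d\|_1$ we also use $\sum_vx_v|b(v)|\le2Z/\eta$. Put $\sigma=W\mu/L$, and note that $U\le\Lambda\sigma$. We maintain a $\kappa$-cut tree of $G^\circ$ with capacities $u$ by Lemma~\ref{lem:tree}. Let $D$ bound its depth, and set $\xi=1/(2^{t+3}\kappa)$.

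Call a non-root node $y$ \emph{bad} if $|\tilde d(V_y)|>4\xi\cp(y)$. While $\sum_{y\text{ bad}}|\tilde d(V_y)|>\sigma$, we perform the following round.
\begin{enumerate}
\item For every bad $y$, shift $V_y$ in the direction of the sign of $\tilde d(V_y)$ by
\[\Delta_y=\frac{\xi}{4D}\max\Bigl\{s_0,\frac{\mu}{\cp(y)}\Bigr\}.\]
\item For every bad $y$, draw $\lceil CL\Delta_y\cp(y)/(\xi\mu)\rceil$ independent samples using (T1).
\item Refresh the sampled arcs and update the cut tree in one batch.
\end{enumerate}

Each node stores $\tilde d(V_y)$ and an offset. The value $z(v)$ is the sum of the offsets on the root path of $v$, minus the same sum for $o$. A shift changes one offset. When the tree changes, we adjust the offsets of moved nodes to preserve $z$, and we update the stored sums along their old and new root paths. This takes $O(D)$ time per changed node and also maintains the list of bad nodes.

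\begin{lemma}\label{lem:local}
With high probability, \eqref{eq:stable} holds throughout the local rounds, and each round decreases $\Phi$. In one phase, the number of rounds is $\Lambda$ times a mild factor, and the number of shifts and samples is $N$ times a mild factor. Whenever the rounds stop, every vertex set $A$ of $G^\circ$ satisfies
\[|\tilde d(A)|\le2^{-t-1}u(\partial A)+2\sigma.\]
\end{lemma}
\begin{proof}
If $a\in\partial V_y$, then $\cp(y)\ge u(a)\ge\mu/s(a)$, so $\Delta_y\le\xi s(a)/(4D)$. An arc lies in $\partial V_y$ for at most $2D$ nodes $y$. One round therefore adds at most $\xi s(a)/2$ to its drift.

Conditioned on the past, an arc that gains drift $\Delta$ in a round escapes sampling with probability at most $\exp(-CL\Delta/(\xi s(a)))$. Starting from any refresh, the process that equals $\exp(CL\cdot\text{drift}/(\xi s(a)))$ until the next refresh, and zero afterward, is thus a supermartingale. So the arc ends a round unrefreshed with drift at least $\xi s(a)/2$ with probability at most $e^{-CL/2}$. By a union bound, every drift stays below $\xi s(a)$, even during a round.

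By \eqref{eq:stable} and (T1), we have $|d(V_y)-\tilde d(V_y)|\le2\xi\cp(y)$ all along the step. The round therefore decreases $\Phi$ by at least
\[\sum_{y\text{ bad}}\tfrac12\Delta_y|\tilde d(V_y)|.\]
This sum is at least $\xi s_0\sigma/(8D)$, which bounds the number of rounds by $O(DL^2/(\xi s_0))$. The term of $y$ is at least $2\xi\Delta_y\cp(y)\ge\xi^2\mu/(2D)$. So the number of samples drawn for $y$ is at most a mild multiple of that term divided by $\mu$. The terms sum to $O(W\mu L)$ over the phase, which bounds the shifts and samples.

For the last claim, extend $A$ by (T2). Up to an additive constant, the indicator of $A$ is a signed sum of the indicators of $V_y$ over the nodes $y$ separated from their parents. Since $\tilde d$ sums to zero,
\[|\tilde d(A)|\le\sigma+4\xi\kappa\,(u(\partial A)+U/\Lambda)\le2^{-t-1}u(\partial A)+2\sigma.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:route}
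When the local rounds stop, there is an arc flow $\bar f$ with
\[|\bar f(a)-f_\psi(a)|\le\frac{3f_\psi(a)}{4\sqrt{\omega_a}}\quad\text{for all }a,\qquad
\sum_{v\text{ not a hub}}x_v\,|(b-I\bar f)(v)|=O(\sigma).\]
It can be computed with high probability in time $N$ times a mild factor.
\end{lemma}
\begin{proof}
Put $u_0=2^{-t-1}u$. We build flows $g_0=0,g_1,\dots,g_t$ in $G^\circ$ with $|g_i|\le(2^i-1)u_0$. By Lemma~\ref{lem:local}, the residual $d_i=\tilde d-Ig_i$ satisfies $|d_i(A)|\le2^iu_0(\partial A)+2\sigma$ for all $A$.

Let $F_i=\|d_i\|_1/2$. Give the arcs undirected capacities $2^iu_0$. Join a source to each vertex with $d_i(v)>0$ and a sink to each vertex with $d_i(v)<0$, by an edge of capacity $|d_i(v)|$. The cut with $A$ on the source side has capacity $F_i-d_i(A)+2^iu_0(\partial A)\ge F_i-2\sigma$. Add a $(1-1/p)$-approximate maximum flow to $g_i$ to obtain $g_{i+1}$. No residual changes sign, so $F_{i+1}\le F_i/p+2\sigma$. As $F_0\le\Lambda\sigma$ and $p^t\ge\Lambda$, we get $F_t=O(\sigma)$.

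Take $\bar f(a)=\tilde f(a)+g_t(a)/x_a$. We have $|g_t|\le u/2$, and \eqref{eq:stable} gives the first bound.
\end{proof}

\subsection{Global steps}

Let $\hat G$ be obtained by contracting each piece, multiplying the connector costs by $H$, and dropping isolated vertices. It has size $O(N/B)$. Build the cost approximator $P$ for $\hat G$.

When the local rounds stop, compute the total excess $\hat d$ of $f_\psi$ at each vertex of $\hat G$. It depends only on the flows on connectors. If $\|P\hat d\|_1\le W\mu$, the phase ends. Otherwise put
\[\hat\psi=P^T\sign(P\hat d)/\alpha,\qquad\lambda=\delta^2/(H^2L^5).\]
Add $\lambda\hat\psi$ to the values $\psi_Q$ and to the hub potentials. Refresh all connector arcs and resume the local rounds.

\begin{lemma}\label{lem:global}
Every global step decreases $\Phi$, and a phase has $O(B)$ of them.
\end{lemma}
\begin{proof}
We have $\langle\hat d,\hat\psi\rangle>W\mu/\alpha$. Applying the upper bound for $P$ to a unit demand across a connector arc $a$ gives $|\nabla\hat\psi(a)|\le Hc(a)$. So the step changes only the values $\tau_a$ of connector arcs, each by at most $\lambda H/\delta\le1$. Recall that $\beta''\le\beta'$, and that $\beta'$ changes by a factor of at most $e$ over a unit interval. By Lemma~\ref{lem:objective}, the change in $\Phi$ is at most
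\[-\lambda W\mu/\alpha+O(W\mu L)\,(\lambda H/\delta)^2=-\Omega(\lambda W\mu/L^3).\]
The number of steps is thus $O(L^4/\lambda)=O(B)$.
\end{proof}

\subsection{Approximation ratio}

\begin{lemma}\label{lem:phase}
At the end of a phase, the flow $\bar f$ of Lemma~\ref{lem:route} satisfies $c(\bar f)\le\OPT+O(W\mu)$ and $\OPT(b-I\bar f)=O(W\mu)$. Moreover, \eqref{eq:inv} holds after $\mu$ is halved.
\end{lemma}
\begin{proof}
Let $b'=b-I\bar f$. To route $b'$, first gather it at one vertex of each piece. This costs $O(L\sigma)=O(W\mu)$. By the choice of $H$, the rest costs no more in $G$ than in $\hat G$. There it differs from $\hat d$ only by the demands of $\bar f-f_\psi$ on the connectors. So it costs at most
\[\|P\hat d\|_1+H\,c(f_\psi)/\sqrt{\omega_0}=O(W\mu).\]

Next, $f_\psi/4\le\bar f\le2f_\psi$, and
\[f_\psi(a)\bigl(c(a)-\nabla\psi(a)\bigr)=-\mu\omega_a\tau_a\beta'(\tau_a)\le\mu\omega_a.\]
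It follows that $c(\bar f)\le\langle b-b',\psi\rangle+2W\mu$. Lemma~\ref{lem:objective} gives $|\nabla\psi(a)|\le(1+O(\delta L))c(a)$. Weak duality then gives $|\langle b',\psi\rangle|=O(W\mu)$ and $\langle b,\psi\rangle\le\OPT+O(\delta LZ)$. Hence
\[\OPT-O(W\mu)\le c(\bar f)\le\langle b,\psi\rangle+O(W\mu)\le\OPT+O(W\mu),\]
where the first inequality holds because $\bar f$ together with a routing of $b'$ routes $b$.

In particular, $c(f_\psi)\le4c(\bar f)=O(Z)$. Since $\tau_a=O(L)$, we have $\beta(\tau_a)\le1+O(\beta'(\tau_a))$. Therefore $\mu\sum_a\omega_a\beta(\tau_a)\le W\mu+O(\delta c(f_\psi))=O(W\mu)$. Also $\OPT-\langle b,\psi\rangle\le O(W\mu)$. After $\mu$ is halved, $\Phi$ is thus at most $O(W\mu)$, which is less than $W\mu L$.
\end{proof}

\begin{lemma}\label{lem:solve}
With high probability, we can improve the given flow in the piece graph with error $O(\zeta)$ in time $N$ times a mild factor.
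\end{lemma}
\begin{proof}
After the last phase, compute $\bar f$ and add a $2$-approximate flow for $b-I\bar f$. Combining opposite arcs does not increase the cost. By Lemma~\ref{lem:phase}, the result routes $b$ at cost $\OPT+O(\zeta Z)$. We return it or the given flow, whichever is cheaper.

There are $O(L)$ phases. In each, the global steps perform $O(B)\cdot O(N/B)$ refreshes, and their products with $P$ and $P^T$ take $NL^{O(1)}$ time. By Lemma~\ref{lem:local}, the cut tree receives $N$ times a mild number of updates, in $\Lambda$ times a mild number of batches. Lemma~\ref{lem:tree} gives the running time.
\end{proof}

\section{Approximation scheme}\label{sec:scheme}

We can now assemble the algorithm.

\begin{theorem}\label{thm:main}
Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges, and positive real costs. Let $b$ be real demands that sum to zero, let $\eps\in(0,1)$, and let $t\ge1$ be an integer. There is a randomized algorithm that, with high probability, computes a flow routing $b$ at cost at most $(1+\eps)\OPT(b)$ in time
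\[m\cdot\eps^{-O(1/t)}\cdot\bigl(2^t\log(n/\eps)\bigr)^{O(t^3)}.\]
In particular, for every fixed $\gamma\in(0,1)$, it can be made to run in $O(\eps^{-\gamma}m\log^{O(\gamma^{-3})}n)$ time.
\end{theorem}
\begin{proof}
Start with a $2$-approximate flow. Lemmas~\ref{lem:solve} and~\ref{lem:pieces} improve flows with error $O(L^2\zeta)$ when the costs are bounded. Lemma~\ref{lem:layers} therefore improves our flow with error $O(L^3\zeta)=O(\eps/L)\le\eps/2$. The result costs at most $(1+\eps)\OPT(b)$. In all, we solve $O(L^5)$ piece graphs of size $O(mL^3)$. The time is thus $m$ times a mild factor, which is the stated bound.

For fixed $\gamma$, choose $t=\Theta(1/\gamma)$ so that the power of $1/\eps$ is at most $\gamma/2$. We have $\log(n/\eps)=O(\log n\cdot\log(2/\eps))$, and any fixed power of $\log(2/\eps)$ is $O(\eps^{-\gamma/2})$.
\end{proof}

For the example in the introduction, take $t=\lceil\log^{1/10}n\rceil$. Finally, the first reduction alone gives a deterministic improvement of Fox's theorem.

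\begin{theorem}
For the same inputs, a flow routing $b$ at cost at most $(1+\eps)\OPT(b)$ can be computed deterministically in $O(\eps^{-1}m\log^{O(1)}n)$ time.
\end{theorem}
\begin{proof}
If $\eps<1/n$, Orlin's algorithm~\cite{Orl93} meets the bound. Otherwise take $t=1$, so that $L=O(\log n)$. Start with a $2$-approximate flow and apply Lemma~\ref{lem:layers} with $\zeta'=\eps/L^2$.

In each subproblem, round the costs up to multiples of $\zeta'/3$ and rescale them to integers of size $n^{O(1)}$. Add bridges and pendant vertices to make the graph connected with at least $n$ vertices. The new edges carry no flow in any feasible solution. For such graphs, the deterministic algorithm of~\cite{GKZ25} finds a $(1+\zeta'/3)$-approximate flow in $O((m/\zeta')\log^{O(1)}n)$ time. This improves the subproblem's flow with error $\zeta'$. The overall error is $O(L\zeta')\le\eps/2$.
\end{proof}

\end{document}
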